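\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\N}{\mathrm N}
\newcommand{\mf}{\mathfrak}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\gge}{\succcurlyeq}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Secondary terms in the counting functions of solvable fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

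\begin{abstract}
For every degree $n$ not divisible by $4$, we show that the smoothed number of solvable degree-$n$ fields with discriminant up to $X$ is an explicit combination of $X$ and $X^{5/6}$, with an error of $O(X^{5/6-\delta})$. For solvable sextic fields we remove the smoothing and show that the secondary term is negative. The main step is to prove that, in these degrees, every solvable Galois group without a transposition accounts for only $O(X^{5/6-\delta})$ fields.
\end{abstract}

\tableofcontents

\part{Introduction}

\section{Statements of the results}

The number of degree-$n$ number fields with absolute discriminant at most $X$ is expected to grow linearly in $X$. This is elementary for $n=2$, and was proved for $n=3,4,5$ in \cite{DH,CDO,Bh4,Bh5}. For cubic fields there is a second term of order $X^{5/6}$, predicted by Roberts \cite{Ro} and established in \cite{BST,TT}. Shankar and Tsimerman \cite{ST1,ST2} recently found a term of the same order in the smoothed count of quartic fields.

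Cubic and quartic fields are solvable, meaning that their Galois closures have solvable Galois group. In this article we show that the two-term expansion persists for solvable fields of arbitrarily large degree. Write $\Delta_K$ for the absolute discriminant of $K$. Let $\psi:\R_{\geq0}\to\R$ be smooth and compactly supported, with Mellin transform $\widetilde\psi$. We set
\[
N_n^{\rm solv}(\psi,X):=\sum_K\psi\Bigl(\frac{\Delta_K}{X}\Bigr),
\]
where $K$ runs over isomorphism classes of solvable fields of degree $n$.

\begin{Theorem}\label{main}
Let $n\geq2$ be an integer not divisible by $4$. There are constants $C_1(n)$, $C_{5/6}(n)$ and $\delta=\delta(n)>0$ such that
\[
N_n^{\rm solv}(\psi,X)=C_1(n)\widetilde\psi(1)\cdot X+C_{5/6}(n)\widetilde\psi(5/6)\cdot X^{5/6}+O(X^{5/6-\delta}).
\]
\end{Theorem}

The closest earlier results are the following. Lemke Oliver \cite{LO} bounds the number of solvable fields of degree $n$ by $O_n(X^C)$ for an absolute constant $C$. Main terms for the Galois groups $S_2\wr H$ and $S_3\wr H$, under growth hypotheses on the number of $H$-fields, are due to Kl\"uners \cite{Kl} and Alberts--Lemke Oliver--Wang--Wood \cite{ALWW}. Taniguchi \cite{Ta} obtains a secondary term for cubic orders over a fixed quadratic field.

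We determine the constants one Galois group at a time, viewing Galois groups as permutation groups on embeddings. Call a field {\it admissible} if it is the top of a tower over $\Q$ in which each step is either quadratic, or solvable of odd degree. This depends only on the Galois group, which we then also call admissible. A primitive solvable extension has prime power degree, so when $4\nmid n$ every solvable field of degree $n$ is admissible.

For a field $F$ of degree $d$ and signature $(r_1,r_2)$, let $\zeta_F^*(1)$ be the residue of $\zeta_F$ at $1$. Define $b_2(F):=0$ and
\begin{gather*}
a_2(F):=\frac{\zeta_F^*(1)}{2^{r_2}\zeta_F(2)\Delta_F^2},\qquad
a_3(F):=\Bigl(\frac23\Bigr)^{r_1}\Bigl(\frac16\Bigr)^{r_2}\frac{\zeta_F^*(1)}{2\zeta_F(3)\Delta_F^3},\\
b_3(F):=\frac16\Bigl(\frac{\Gamma(1/3)^3}{2\pi}\Bigr)^{d}\Bigl(\frac{3+\sqrt3}{2}\Bigr)^{r_1}\Bigl(\frac{\sqrt3}{2}\Bigr)^{r_2}
\frac{\zeta_F^*(1)\zeta_F(1/3)}{\zeta_F(2)\zeta_F(5/3)\Delta_F^3}.
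\end{gather*}

\begin{Theorem}\label{groups}
For every $n\geq2$ there is a $\delta>0$ such that the following holds for every admissible group $G\subset S_n$.
\begin{itemize}
\item[\rm(a)] If $G$ contains no transposition, then there are $O(X^{5/6-\delta})$ fields $K$ with Galois group $G$ and $\Delta_K\leq X$.
\item[\rm(b)] Otherwise $G=S_m\wr H$ with $m\in\{2,3\}$, and
\[
\sum_{K}\psi\Bigl(\frac{\Delta_K}X\Bigr)=\Bigl(\sum_F\frac{a_m(F)}{|\Aut F|}\Bigr)\widetilde\psi(1)\cdot X+\Bigl(\sum_F\frac{b_m(F)}{|\Aut F|}\Bigr)\widetilde\psi(5/6)\cdot X^{5/6}+O(X^{5/6-\delta}).
\]
Here $K$ and $F$ run over the fields with Galois groups $G$ and $H$ respectively, and both series converge absolutely.
\end{itemize}
\end{Theorem}

Theorem \ref{main} follows by summing over $G$. In particular, $C_1(n)>0$ exactly when $\gcd(n,6)>1$, and $C_{5/6}(n)$ is the sum of $b_3(F)/|\Aut F|$ over the solvable fields of degree $n/3$.

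In degree six, where the solvable fields are precisely the imprimitive ones, no smoothing is needed.

\begin{Theorem}\label{sextic}
For some $\delta>0$, the number of solvable sextic fields with $\Delta_K\leq X$ is
\[
C_1(6)\cdot X+\tfrac65C_{5/6}(6)\cdot X^{5/6}+O(X^{5/6-\delta}),
\]
and $C_{5/6}(6)<0$.
\end{Theorem}

\begin{Remark}
\begin{itemize}
\item[(a)] The theorems are unconditional. We use the Brauer--Siegel theorem and make no claim that the implied constants are effective.
\item[(b)] If $\zeta_F$ has no zero in $[2/3,1)$, then $b_3(F)<0$. So under GRH, $C_{5/6}(n)<0$ whenever $3\mid n$. For $n>6$ we do not prove unconditionally that this constant is nonzero.
\item[(c)] We say nothing about nonsolvable fields, and in particular we do not obtain a secondary term for $S_5$-quintic fields. When $4\mid n$, Theorem \ref{groups} covers only the admissible fields. The chief obstacle is a primitive quartic step over a varying base, for which our bounds fall short of $X^{5/6}$.
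\end{itemize}
\end{Remark}

\section{Outline of the proofs}

We prove Theorem \ref{groups} by induction on $n$. An admissible field $K$ is a primitive extension of a smaller admissible field $F$, of degree $m$ equal to $2$ or to an odd prime power. We call $K/F$ the {\it top step}. By induction there are $O(D)$ choices of $F$ with $\Delta_F\leq D$, so the problem is to count top steps uniformly in $F$.

\subsection{Proof strategy: Theorem \ref{groups}(a)}

We first bound the number of solvable extensions of $F$ with prescribed ramification, using relative class groups. This settles $m=2$ and $m\geq11$. For $m=7$ and $m=9$ it gives exactly $X^{5/6}$, and small savings in class group torsion suffice.

For $m=3$ and $m=5$ it gives only $X$. The method of Ellenberg--Venkatesh \cite{EV} lowers this, in both cases, to exactly $X^{5/6}$. That method uses ideals so small that they satisfy no relation in the class group. We take slightly larger ideals and count the relations that appear.
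\begin{itemize}
\item For $m=3$, relations give integral points on Mordell curves, to which we apply a theorem of Helfgott--Venkatesh \cite{HV}. Over $\Q$, this combination is due to Chan--Koymans \cite{CK}.
\item For $m=5$, we replace multiplication by $5$ with its factor $2+\sigma$, where $\sigma$ generates the Galois group of the cyclic quartic resolvent. We then count the relations in all resolvents at once, in the spirit of Heath-Brown--Pierce \cite{HBP}. The Galois symmetry turns this count into a divisor problem.
\end{itemize}

\subsection{Proof strategy: Theorem \ref{groups}(b)}

The secondary term comes from the pole at $5/6$ of the Shintani zeta function of cubic rings over $\cO_F$. To sum over $F$, we need a bound on the number of cubic rings of small relative discriminant. We obtain it by the propagation of orders introduced by Lemke Oliver--Wang--Wood \cite{LWW}, applying Part (a) in lower degree to discard the base fields that may lack small ideals. We then pass from rings to fields with the switching identity of \cite{BST}. As in \cite{ST1}, we bound the residues that arise by evaluating our expansion at a well-chosen point.

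\subsection*{Outline of the paper}

Part II collects the algebraic and analytic tools. In Parts III and IV we assume Theorem \ref{groups} in all degrees below $n$ and prove, respectively, (a) and (b) in degree $n$. Theorem \ref{sextic} is proved in \S\ref{s:sextic}.

\part{Setup}

\section{Preliminaries}

\subsection{Conventions}

Fix $n$. All number fields below have degree bounded in terms of $n$. Implied constants may depend on $n$, $\psi$ and $\epsilon$, but never on a field. We take $X$ to be large and write $A\lle B$ if $A\ll X^\epsilon B$ for all $\epsilon>0$. In such estimates all discriminants and norms are at most $X^{O(1)}$.

For an \'etale $F$-algebra $K$, we write $\Delta_{K/F}=\Delta_K/\Delta_F^{[K:F]}$ for the norm of the relative discriminant. The {\it house} of an algebraic integer is the largest absolute value of a conjugate. We freely use the divisor bound, the convexity bound for Hecke $L$-functions, and the Brauer--Siegel theorem. The logarithmic vector of a non-torsion unit has length $\gg1$. Hence an integral ideal has $\lle1$ generators of house at most $X^{O(1)}$.

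The letter $S$ denotes a set of rational primes which contains all primes up to $n$ and has product at most $X^{O(1)}$. Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$ and $\infty$. If $V$ is a module of bounded size, the classes unramified at all finite primes have index $O(1)^{|S|}\lle1$ in $H^1(G_{F,S},V)$. In particular, for bounded $k$,
\begin{equation}\label{cft}
|\Cl_F[k]|\leq|\Hom(G_{F,S},\Z/k\Z)|\lle|\Cl_F[k]|\lle\Delta_F^{1/2}.
\end{equation}

\subsection{Galois groups and discriminants}

The {\it index} of a permutation is the number of points minus the number of orbits. At a prime of residue characteristic greater than $n$, the discriminant exponent of an algebra of degree at most $n$ is the index of a generator of inertia. At the other primes it is $O(1)$.

\begin{lemma}\label{transp}
Let $K$ be an admissible field whose Galois group $G$ contains a transposition. Then $K$ has a unique maximal proper subfield $F$. This field is admissible, $m=[K:F]$ is $2$ or $3$, and $\Aut K=\Aut(K/F)$. Moreover $G=S_m\wr H$, where $H$ is the Galois group of $F$.
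\end{lemma}

\begin{proof}
Declare $i\sim j$ if $i=j$ or $(i\,j)\in G$. The classes are blocks of some size $m\geq2$, and $G$ contains the symmetric group of each. So $G=S_m\wr H$. Let $B$ be the class of a point, and let $B'$ be any block of size greater than $1$ through that point. If $B'\subset B$ then $B'=B$. Otherwise the symmetric group of $B$ fixes a point of $B'$, hence preserves $B'$, and so $B\subset B'$. This proves uniqueness. Thus $K/F$ is the top step, and $m\in\{2,3\}$. Finally, an automorphism of $K$ commutes with the transpositions in $G$, so it preserves each class.
\end{proof}

If $K/F$ is primitive and solvable, then by Galois' theorem its set of $F$-embeddings is a torsor under an irreducible $\F_p$-linear Galois module $V$. If $K/F$ is unramified outside $S$, it is determined by $V$ and a class in $H^1(G_{F,S},V)$.

\begin{lemma}\label{dual}
Let $K$ be the \'etale $F$-algebra of a torsor under an $\F_p$-linear Galois module $V$ with $3\leq|V|\leq n$. Let $K_\Omega$ be the algebra of a Galois-stable set $\Omega\subset V^*\smallsetminus\{0\}$. Let $f$ be the product of the rational primes greater than $n$ which divide $\Delta_{K/F}$ and above which $V$ is unramified. Then
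\[
\Delta_F\Delta_{K_\Omega}f^2\ll\Delta_K.
\]
\end{lemma}

\begin{proof}
A Galois element $g$ fixes either $0$ or $|V^g|=|(V^*)^g|$ points of the torsor. By Burnside's lemma, its index on the torsor is at least its index on $V^*$, and hence on $\Omega$. A nontrivial translation has index at least $2$ on the torsor and $0$ on $\Omega$. Finally $|\Omega|\leq|V|-1$.
\end{proof}

\subsection{Relative class groups}

Let $\Cl(M/E)$ be the kernel of the norm $\Cl_M\to\Cl_E$. The cokernel has bounded order, and the regulators satisfy $R_M\gg R_E$ by \cite{FS}. The Brauer--Siegel theorem therefore gives, as in \cite[\S2]{LWW},
\begin{equation}\label{rel}
|\Cl(M/E)|\ll\frac{h_M}{h_E}\ll\frac{h_MR_M}{h_ER_E}\lle\Bigl(\frac{\Delta_M}{\Delta_E}\Bigr)^{1/2}.
\end{equation}
If $M/E$ is quadratic, the kernel of $\Cl_E\to\Cl_M$ embeds in $H^1(\Gal(M/E),\cO_M^\times)$ and so has bounded order.

\begin{lemma}\label{coh}
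\begin{itemize}
\item[\rm(a)] Let $M/E$ be unramified outside $S$ and of degree prime to $p$. Let $W$ be the sum-zero submodule of $\Ind_M^E\F_p$. Then $|H^1(G_{E,S},W)|\lle|\Cl(M/E)[p]|$.
\item[\rm(b)] For odd $p$, we have $\sum_\chi|H^1(G_{E,S},\F_p(\chi))|\lle T^{1/2}$, where the sum is over all $\chi:G_{E,S}\to\{\pm1\}$ whose conductor satisfies $\Delta_E\N\mf f(\chi)\leq T$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\Ind_M^E\F_p=\F_p\oplus W$ and $\Cl_M[p]\cong\Cl_E[p]\oplus\Cl(M/E)[p]$. So (a) follows from Shapiro's lemma and \eqref{cft}.

In (b), the trivial character is covered by \eqref{cft}, and there are $\lle|\Cl_E[2]|$ others. Let $M$ be the field cut out by one of them. Then $\Cl(M/E)$ contains the image of $\Cl_E[2]$, a $2$-group of order $\gg|\Cl_E[2]|$. By \eqref{rel} we obtain $|\Cl(M/E)[p]|\lle T^{1/2}/|\Cl_E[2]|$, and (a) finishes the proof.
\end{proof}

\subsection{Shintani zeta functions over a number field}

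Let $F$ have degree $d$. A {\it cubic ring} $R$ is an $\cO_F$-order in an \'etale cubic $F$-algebra, and $\Delta(R)$ denotes the norm of its discriminant over $\cO_F$. At a prime $\mf p$, the ring $R$ corresponds to a binary cubic form. Let $\omega_{\mf p}(R)$ be the number of zeros of this form in $\mathbb P^1(\cO_F/\mf p)$. It is at most $3$ unless the form vanishes modulo $\mf p$. That happens exactly when $R=\cO_F+\mf pR'$ for a unique ring $R'$, and then $\Delta(R)=\N\mf p^4\Delta(R')$.

For squarefree $\mf m$, put $\omega_{\mf m}=\prod_{\mf p\mid\mf m}\omega_{\mf p}$ and
\[
\xi_F(s,\mf m):=\sum_R\frac{\omega_{\mf m}(R)}{|\Aut R|\,\Delta(R)^{s}},\qquad\xi_F(s):=\xi_F(s,\cO_F),\qquad N_F(Z):=\sum_{\Delta(R)\leq Z}\frac1{|\Aut R|}.
\]
The next result is a specialization of the theory of Wright \cite{Wr} and Datskovsky--Wright \cite{DW1}.

\begin{theorem}\label{shintani}
The function $\xi_F(s,\mf m)$ is meromorphic, with polynomial growth in vertical strips. Its only poles are at $1$ and $5/6$, and are at most simple.
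\begin{itemize}
\item[\rm(a)] The residue of $\xi_F(s)$ at $1$ is $O(\zeta_F^*(1))$. The residue of $\xi_F(s,\mf m)$ at $5/6$ is
\[
b_3(F)\Delta_F^{5/2}\zeta_F(2)\zeta_F(5/3)\prod_{\mf p\mid\mf m}(1+\N\mf p^{-1/3}).
\]
\item[\rm(b)] For fixed $u>0$, we have
\[
\xi_F(-u+it,\mf m)\ll\bigl((1+|t|)^d\Delta_F\bigr)^{2+4u}\N\mf m^{3+4u+\epsilon}\xi_F(1+u).
\]
\end{itemize}
\end{theorem}

\begin{proof}
Our function is the sum, over archimedean types, of the Dirichlet series attached in \cite{Wr,DW1} to the function $\Phi=\omega_{\mf m}$ on integral forms over the finite adeles. The continuation is proved there. The residues for $\mf m=\cO_F$ are written out in \cite{Ta}. The residue at $5/6$ is a product of local distributions. On invariant functions, the one at $\mf p$ is proportional to integration against $|f(1,0)|_{\mf p}^{-2/3}df$. For this measure, normalized to have mass $1$, the point $[1:0]$ is a zero with probability $q^{-1/3}$, where $q=\N\mf p$. Each of the other $q$ points is a zero with probability $1/q$. This gives (a).

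The functional equation expresses the series for $\Phi$ at $-u+it$ as a combination of the series for $\widehat\Phi$ at $1+u-it$. The coefficients depend only on the signature of $F$ and are $\ll(1+|t|)^{d(2+4u)}$. The function $\widehat\Phi$ is supported on $(\mf d\mf m)^{-1}$ times the dual lattice, where $\mf d$ is the different, and the dual lattice consists of integral forms. Rescaling contributes $(\Delta_F\N\mf m)^{4+4u}$, and the self-dual measure contributes $\Delta_F^{-2}$.

It remains to bound the finite Fourier transform of $\omega_{\mf p}$. This function is the sum of the indicator functions of $q+1$ distinct hyperplanes. So its normalized transform is at most $1/q$ away from $0$, and at most $2$ at $0$. The rescaled dual series are therefore $\ll\N\mf m^{-1+\epsilon}\sum_{\mf c\mid\mf m}\N\mf c^{-3}\xi_F(1+u)$, which gives (b).
\end{proof}

\begin{lemma}\label{cubic}
We have $N_F(Z)\ll\Delta_F^{1/2+\epsilon}Z^{3/2+\epsilon}$ and $N_F(Z)\ll\Delta_F^\epsilon(Z+\Delta_F^3)$. Consequently $N_F(Z)\ll\Delta_F^{4/3+\epsilon}Z$ and $\xi_F(1+\epsilon)\ll\Delta_F^{4/3+\epsilon}$.
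\end{lemma}

\begin{proof}
An \'etale cubic algebra with $\Delta_{K/F}=k$ is a torsor under some $\F_3(\chi)$ with $\N\mf f(\chi)\leq k$. By Lemma \ref{coh}(b) there are $\ll(\Delta_Fk)^{1/2+\epsilon}$ of them. An order in $K$ is determined by a sublattice of $\cO_K/\cO_F$, and the zeta function of these sublattices is $\zeta_F(s)\zeta_F(s-1)$. Hence $\xi_F(3/2+\epsilon)\ll\Delta_F^{1/2+\epsilon}$, and the first bound follows.

Now majorize $N_F(Z)$ by a smooth sum and move the contour to $\Re s=-1/2-\epsilon$. Both residues are $O(\Delta_F^\epsilon)$, since $\zeta_F(1/3)\ll\Delta_F^{1/3+\epsilon}$. So for $Z\geq1$ we have $N_F(Z)\ll\Delta_F^\epsilon(Z+\Delta_F^{9/2}Z^{-1/2})$. This gives the second bound for $Z\geq\Delta_F^3$, and monotonicity gives it for smaller $Z$. The last assertions follow by using the first bound for $Z\leq\Delta_F^{5/3}$ and the second otherwise.
\end{proof}

\section{The counting tools}

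\subsection{Ideals of small norm}

Let $I_M(Y)$ be the number of integral ideals of $M$ with norm at most $Y$. The following is a large values argument of Hal\'asz--Montgomery type.

\begin{proposition}\label{ideals}
Fix a field $E$, and consider the extensions $M/E$ with $\Delta_M\ll X$ that are quadratic or non-Galois cubic. Outside an {\rm exceptional} set of $O(X^{1/100})$ of them, we have $I_M(Y)\gge Y$ for all $Y\geq\Delta_E^{1/2}X^{1/100}$.
\end{proposition}

\begin{proof}
There are $X^{O(1)}$ such $M$. Write $\zeta_M(s)/\zeta_E(s)=L(s,\rho_M)=\sum\lambda_M(\mf a)\N\mf a^{-s}$, and put $\Lambda_M(y)=\sum_{\N\mf a\leq y}\lambda_M(\mf a)$. The $\rho_M$ are distinct, real, irreducible and monomial. So for $M\neq M'$, the function $L(s,\rho_M\otimes\rho_{M'})$ is a product of Hecke $L$-functions of nontrivial characters. The series $\sum\mu^2(\mf n)\lambda_M(\mf n)\lambda_{M'}(\mf n)\N\mf n^{-s}$ equals this function times an Euler product which is $\lle1$ on $\Re s\geq3/4$. Its smoothed partial sums of length $U$ are therefore $\ll X^{O(1)}U^{3/4}$. By duality there is a constant $A=A(n)\geq1$ such that
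\begin{equation}\label{ls}
\sum_M\Bigl|\sum_{\N\mf n\leq U}\mu^2(\mf n)c(\mf n)\lambda_M(\mf n)\Bigr|^2\lle(U+X^AU^{3/4})\sum_{\N\mf n\leq U}|c(\mf n)|^2.
\end{equation}
After enlarging $A$, convexity gives $\Lambda_M(y)\ll y^{1-\beta}$ for all $y\geq X^A$, provided that $\beta>0$ is small. Fix such a $\beta$ with $13A\beta\leq1/100$.

Let $X^{1/200}\leq y\leq X^A$, and choose $k=O(1)$ such that $U=y^k$ lies in $[X^{4A},X^{5A}]$. Expand $\Lambda_M(y)^k$. Write each product $\mf a_1\cdots\mf a_k$ as $\mf m\mf n$, with $\mf m$ powerful and $\mf n$ squarefree and prime to $\mf m$. Once the $\mf m$-parts of the $\mf a_i$ are fixed, the remaining sum is as in \eqref{ls}, with length $U/\N\mf m$ and coefficients $\lle1$ independent of $M$. The triangle inequality gives
\[
\Bigl(\sum_M|\Lambda_M(y)|^{2k}\Bigr)^{1/2}\lle\sum_{\mf m\text{ powerful}}\Bigl(\frac U{\N\mf m}+X^{A/2}\Bigl(\frac U{\N\mf m}\Bigr)^{7/8}\Bigr)\ll U.
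\]
So $|\Lambda_M(y)|>y^{1-\beta}$ for only $\lle X^{10A\beta}$ fields. Apply this to the $\lle X^{2A\beta}$ values of $y$ in a geometric progression of ratio $1+X^{-2A\beta}$. Between consecutive values, $\Lambda_M$ changes by $O(y^{1-\beta})$. Hence all but $O(X^{1/100})$ fields satisfy $\Lambda_M(y)\ll y^{1-\beta}$ for every $y\geq X^{1/200}$.

For these fields, partial summation gives $L(s,\rho_M)\lle|s|X^{\beta/400}$ on $\Re s=1-\beta/2$. On the same line $\zeta_E(s)\lle|s|^{O(1)}\Delta_E^{\beta/4}$. A smooth minorant of $I_M(Y)$ therefore equals
\[
c\,\zeta_M^*(1)Y+O\Bigl(X^\epsilon Y\bigl(\Delta_E^{1/2}X^{1/200}/Y\bigr)^{\beta/2}\Bigr)
\]
for a constant $c>0$. Since $\zeta_M^*(1)\gge1$, the proposition follows.
\end{proof}

\subsection{Torsion and relations}

Let $M/E$ be quadratic with nontrivial automorphism $\tau$, and put $z=\Delta_{M/E}$. We let $\phi$ act on ideals of $M$ in one of two ways:
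\begin{itemize}
\item $\phi$ is an odd prime $p$, and we set $w=p$;
\item $\phi=2+\sigma$ for some $\sigma\in\Aut M$ with $\sigma^2=\tau$, and we set $w=3$.
\end{itemize}
In both cases $\N(\mf a^\phi)=\N\mf a^w$. Let $C$ be the cokernel of $\Cl_E\to\Cl_M$, and set $h_\phi(M):=|C/C^\phi|$. By \eqref{rel}, $h_\phi(M)\lle(\Delta_Ez)^{1/2}$.

A {\it relation of size $Y$} is an element $\alpha\in\cO_M\smallsetminus E$ such that $\alpha\cO_M=\mf y^\phi\mf e$ for ideals $\mf y\subset\cO_M$ and $\mf e\subset\cO_E$, with
\begin{equation}\label{relation}
z^{1/w}\ll\N\mf y\leq Y^2,\qquad\N\mf e\ll\Delta_E^{1/2},\qquad\operatorname{house}(\alpha)\ll(\Delta_E\N\mf y^w)^{1/[M:\Q]}.
\end{equation}
The implied constants are those produced by the proof below. Let $\mathcal R_M(Y)$ be the number of relations of size $Y$. It vanishes if $Y$ is at most a small multiple of $z^{1/2w}$. The following refines the Ellenberg--Venkatesh lemma \cite{EV}, whose relative form appears in \cite{LWW}.

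\begin{proposition}\label{ev}
Suppose that $\Delta_M\ll X$, that $M/E$ is not exceptional, and that $\Delta_E^{1/2}X^{1/100}\leq Y\leq X$. Then
\[
h_\phi(M)\lle(\Delta_Ez)^{1/2}\Bigl(\frac1Y+\frac{\mathcal R_M(Y)}{Y^2}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the set of ideals $\mf a\subset\cO_M$ with $\N\mf a\leq Y$ and $\mf a$ prime to $\tau\mf a$. Every ideal of norm at most $Y$ is the product of an element of $\mathcal S$, an ideal of $\cO_E$, and a squarefree product of ramified primes. Hence
\[
I_M(Y)\lle\sum_{\mf a\in\mathcal S}(Y/\N\mf a)^{1/2}\lle(Y|\mathcal S|)^{1/2},
\]
and so $|\mathcal S|\gge Y$.

For $\alpha\in M^\times$, let $\ell(\alpha)$ be the logarithmic vector of $\alpha/\tau\alpha$. It lies in the $(-1)$-eigenspace $L$ of $\tau$ on logarithmic space. Writing $J$ for groups of fractional ideals, define
\[
\mathcal A:=\bigl(J_M/J_E\times L\bigr)\big/\{(\alpha\cO_M,\ell(\alpha)):\alpha\in M^\times\}.
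\]
This is an extension of $C$ by $L/\Lambda$, where $\Lambda=\{\ell(\alpha):\alpha\cO_M\in J_E\}$. The group $\Lambda$ consists of logarithmic vectors of units, so its nonzero elements have length $\gg1$. It contains $\ell(\cO_M^\times)$, which is twice the projection of the unit lattice of $M$ to $L$. The kernel of that projection contains the unit lattice of $E$ with bounded index. So $\Lambda$ is a lattice of covolume $\ll R_M/R_E$. By \eqref{rel}, the preimage of $C^\phi$ in $\mathcal A$ can be divided into $\lle(\Delta_Ez)^{1/2}/h_\phi(M)$ cells, each lying in one component and having diameter $O(1)$.

The points $(\mf a^\phi,0)$ for $\mf a\in\mathcal S$ lie in these cells. By Cauchy--Schwarz, it suffices to show that the number of pairs $\mf a\neq\mf b$ sharing a cell is $\lle\mathcal R_M(Y)$.

Given such a pair, put $\mf y=\mf a\cdot\tau\mf b$. Then $\mf y^\phi=\alpha\mf c$ with $\mf c\in J_E$ and $\ell(\alpha)=O(1)$. By Minkowski's theorem, we may multiply $\alpha$ by a nonzero element of $\mf c$ so that it satisfies the house bound in \eqref{relation}. Then $\alpha\cO_M=\mf y^\phi\mf e$ with $\mf e\subset\cO_E$ and $\N\mf e\ll\Delta_E^{1/2}$.

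The map $\phi$ is injective on ideals inverted by $\tau$, because $(2+\sigma)(2-\sigma)$ acts on them as $5$. Since $\mf y\neq\tau\mf y$, we get $\alpha\notin E$. Finally, $\alpha-\tau\alpha$ is divisible by $\mf e$ times the different of $M/E$, and its norm is $\ll|\N\alpha|$ because $\ell(\alpha)=O(1)$. Hence $z\ll\N\mf y^w$. So $\alpha$ is a relation. It arises from $\lle1$ pairs, as $\mf a$ and $\tau\mf b$ divide it.
\end{proof}

\part{Fields without a Transposition}

\section{Extensions with prescribed ramification}

\begin{proposition}\label{mult}
Fix $F$ and $S$, and let $Q\geq1$. Consider the solvable extensions $K/F$ of degree $m\leq n$ that are unramified outside $S$ and satisfy $\Delta_K/\Delta_F\leq Q$.
\begin{itemize}
\item[\rm(a)] There are $\lle Q$ of them.
\item[\rm(b)] There are $\lle Q^{1/2}$ which are towers of extensions of prime degree.
\item[\rm(c)] If $m$ is odd, there are $\lle Q^{3/4}$ which are primitive.
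\end{itemize}
\end{proposition}

\begin{proof}
We induct on $m$, for all base fields at once. Bounds (a) and (b) multiply in towers, after placing the intermediate discriminant in a dyadic range. So assume that $K/F$ is primitive, with module $V$ over $\F_p$. The case $m=2$ is \eqref{cft}. Note that if $V$ embeds in a module $W$ of bounded size, then $|H^1(V)|\ll|H^1(W)|$, and that $W$ has $O(1)$ submodules.

\medskip\noindent{\it Odd $p$.} Choose $\lambda\in V^*\smallsetminus\{0\}$. Let $E$ be the field of definition of $\{\pm\lambda\}$, and let $\chi$ be the character by which $G_{E,S}$ acts on $\lambda$. As $V$ is irreducible, it embeds in $\Ind_E^F\F_p(\chi)$. Let $\Omega$ be the set of conjugates of $\pm\lambda$. Then $\Delta_{K_\Omega}=\Delta_E^2\N\mf f(\chi)$. By Lemma \ref{coh}(b), the number of $K$ with a given $E$ and with $\Delta_{K_\Omega}\leq Q'$ is
\begin{equation}\label{odd}
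\lle(Q'/\Delta_E)^{1/2},\qquad\text{and is zero unless }\Delta_E\leq Q'^{1/2}.
\end{equation}
Now sum over $E$, which has degree less than $m$ over $F$. Using (a) gives $\lle Q'^{3/4}$. If $E/F$ is a tower of extensions of prime degree, using (b) gives $\lle Q'^{1/2}$. By Lemma \ref{dual} we may take $Q'\ll Q$. This proves (a) and (c). It also proves (b), since $E/F$ is cyclic when $m$ is prime.

\medskip\noindent{\it The case $p=2$ and $m\geq4$.} Let $\Gamma\neq1$ be the image of Galois in ${\rm GL}(V)$, and let $A$ be a minimal normal subgroup. It is an elementary abelian $\ell$-group. By irreducibility it has no nonzero fixed vector in $V^*$, so $\ell$ is odd. Choose $\lambda\neq0$ in an irreducible $A$-submodule of $V^*$. The orbit $A\lambda$ has $\ell$ elements, and they sum to $0$.

Let $M\supset E$ be the fixed fields of the stabilizer $\Gamma_\lambda$ and of $A\Gamma_\lambda$. Then $[M:E]=\ell$, and $V$ embeds in $\Ind_E^FW$ with $W$ as in Lemma \ref{coh}(a). Place $\Delta_E$ and $\Delta_M$ in dyadic ranges. By induction there are $\lle\Delta_E/\Delta_F$ choices for $E$, and then $\lle(\Delta_M/\Delta_E)^{1/2}$ choices for $M$. By Lemma \ref{coh}(a) and \eqref{rel}, there are then $\lle(\Delta_M/\Delta_E)^{1/2}$ choices for $K$. The product is at most $\Delta_M$, which is $\ll Q$ by Lemma \ref{dual}.
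\end{proof}

\section{Top steps of degree $2$ or at least $9$}

For the rest of Part III, $K$ runs over the admissible fields of degree $n$ with $\Delta_K\leq X$ whose Galois group has no transposition. Choose a top step $K/F$, of degree $m$. We may assume that $D\leq\Delta_F<2D$, so that there are $O(D)$ choices for $F$. Put $Z=X/D^m\geq\Delta_{K/F}$. Let $S$ consist of the primes up to $n$ and the primes dividing $\Delta_{K/F}$.

If every nontrivial element of the Galois group of $K/F$ has index at least $a$, then there are $O(Z^{1/a})$ choices for $S$. When $m$ is a power of an odd prime $p$, a nontrivial affine map fixes at most $m/p$ points. So we may take
\[
a=\frac m2\Bigl(1-\frac1p\Bigr)\geq\frac m3.
\]
Moreover, no prime greater than $n$ divides $\Delta_K$ exactly once, since its inertia would be a transposition. So for every $m$ there are $\lle Z^{1/2}$ choices for $S$ once $F$ is fixed.

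For $m=2$, it follows from \eqref{cft} that there are $\lle D^{3/2}Z^{1/2}\leq X^{3/4}$ fields.

\subsection{The case $m\geq11$}

If each pair $(F,S)$ gives $\lle(X/D)^\theta$ fields, then the total is
\begin{equation}\label{total}
\lle DZ^{1/a}(X/D)^\theta\leq X^{\theta+1/a}.
\end{equation}
By Proposition \ref{mult}, the exponent is at most $1/2+1/5$ for prime $m\geq11$. For $m\geq49$ it is at most $3/4+1/16$.

Now let $m\in\{9,25,27\}$, and suppose that Galois is not transitive on $(V^*\smallsetminus\{0\})/\pm1$. By Lemma \ref{dual}, we can choose $\lambda$ in \eqref{odd} so that $Q'\ll(X/D)^{1/2}$. Then $\theta=3/8$, and the exponent is at most $3/8+1/3$.

If Galois is transitive, the extension $E/F$ in \eqref{odd} has degree $(m-1)/2$. For $m=27$ this is prime. For $m=25$, the field $E$ is quadratic over the field of definition of the line $\F_5\lambda$, which is a solvable sextic extension of $F$. In both cases $E/F$ is a tower of extensions of prime degree. So $\theta=1/2$, and the exponent is at most $1/2+1/9$. All of these exponents are less than $5/6$.

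\subsection{The case $m=9$}

Only the transitive case remains. Here $E/F$ is quartic and corresponds to the four lines in $V^*$. Let $R$ be its cubic resolvent algebra. Then $E$ is a torsor under the sum-zero summand of $\Ind_R^F\F_2$. So $D\Delta_R\ll\Delta_E$ by Lemma \ref{dual}, and each pair $(R,S)$ gives $\lle|\Cl_R[2]|$ fields $E$.

By \cite[Theorem 1.1]{BSTTTZ} and genus theory, a field of degree $d$ and discriminant $\Delta$ has $O(\Delta^{1/2-1/(2d)+\epsilon})$ ideal classes of order $2$. Thus $|\Cl_R[2]|\lle\Delta_R^{1/2-\delta_1}$ with $\delta_1=1/(2n)$. By \eqref{odd}, the number of $K$ is
\begin{equation}\label{nine}
\lle\frac{X^{1/2}}D\sum_F\sum_{(R,S)}\Delta_R^{-\delta_1}.
\end{equation}

Let $\chi$ be the sign character of $R/F$, and put $c=\N\mf f(\chi)\leq\Delta_R$. An affine map of $\F_3^2$ of index $3$ is a reflection, and so acts on the four lines as a transposition. Hence every prime greater than $n$ in $S$ either divides $c$ or divides $\Delta_{K/F}$ at least four times. It follows that $c^3\ll Z$, and that each $\chi$ allows $O((Z/c^3)^{1/4})$ sets $S$.

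Given $\chi$ and $S$, the number of $R$ is at most $|H^1(G_{F,S},\F_3(\chi))|$. Up to a factor $\lle1$, this is the number of unramified classes. These classes define cubic algebras with sign character $\chi$ and discriminant $\mf f(\chi)$, each algebra arising at most twice. So by Lemma \ref{cubic}, the terms with $T\leq c<2T$ contribute to the inner sum in \eqref{nine}
\[
\lle N_F(2T)\,T^{-\delta_1}(Z/T^3)^{1/4}\lle D^{4/3}Z^{(1-\delta_1)/3}\leq X^{(1-\delta_1)/3}.
\]
There are therefore $\lle X^{5/6-\delta_1/3}$ fields.

\section{Top steps of degree $3$, $5$ and $7$}

Let $m=p\in\{3,5,7\}$. Then $V=\F_p(\chi)$ for a character $\chi$ of some order $e\mid p-1$. Let $M/F$ be the cyclic extension that it cuts out. By \eqref{cft}, each $(F,S)$ gives $\lle D^{1/2}$ characters.

\subsection{Reductions}

If $p\geq5$ and $e$ is odd, we may take $a=4$ in \eqref{total}, which gives $X^{3/4}$. If $(p,e)=(3,1)$, there are $\lle D^{3/2}Z^{1/2}=X^{1/2}$ fields. If $(p,e)=(5,2)$, then $\N\mf f(\chi)^2\ll Z$, and Lemma \ref{coh}(b) gives $\lle DZ^{1/2}(DZ^{1/2})^{1/2}\leq X^{3/4}$ fields.

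This leaves $(p,e)=(3,2)$, $(5,4)$, $(7,2)$ and $(7,6)$. Let $E\supset F$ be the subfield of index $2$ in $M$, and put $z=\Delta_{M/E}$. For $p=3,7$ take $\phi=p$. For $p=5$ take $\phi=2+\sigma$, where $\chi(\sigma)=-2$. Since $p\nmid e$, the classes in $H^1(G_{F,S},V)$ are the equivariant homomorphisms $G_{M,S}\to V$. The unramified ones factor through $C/C^\phi$. Hence
\begin{equation}\label{triple}
\text{each triple $(F,\chi,S)$ gives $\lle h_\phi(M)\lle(\Delta_Ez)^{1/2}$ fields $K$.}
\end{equation}
The set $S$ is determined by $M/F$ and the integer $f$ of Lemma \ref{dual}. That lemma gives
\begin{equation}\label{size}
\Delta_E^2zf^2=\Delta_Mf^2\ll X.
\end{equation}
So each $M/E$ gives $\lle(X/\Delta_E)^{1/2}$ fields $K$. The field $E$ is admissible of degree less than $n$, and $\Delta_E\ll X^{1/2}$. By induction and Proposition \ref{ideals}, the exceptional extensions $M/E$ contribute $\lle X^{3/4+1/100}$ in total. We discard them and place $z$ in a dyadic range.

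\subsection{The case $p=7$}

There are $\lle D^{3/2}Z^{1/3}\leq X^{1/3}$ triples, and $(\Delta_Ez)^{1/2}\ll(Xz)^{1/4}$ by \eqref{size}. So the range $z\leq X^{0.95}$ contributes $\lle X^{0.821}$. In the remaining range $\Delta_E\ll X^{0.025}$, and Proposition \ref{ev} applies with $Y=X^{0.05}$. There are no relations, as $Y^{14}=X^{0.7}$. The contribution is $\lle X^{5/6-0.05}$.

\subsection{The cases $p=3$ and $p=5$ away from the critical range}

We claim that in both cases
\begin{equation}\label{two}
\#\{K\}\lle(Xz)^{1/2}\qquad\text{and}\qquad\sum_{(F,\chi,S)}(\Delta_Ez)^{1/2}\lle X^{2/3}z^{1/3}.
\end{equation}

For $p=3$ we have $E=F$, and there are $\lle DZ^{1/2}$ pairs $(F,S)$. By Lemma \ref{coh}(b), each gives $\lle(Dz)^{1/2}$ fields. This is the first bound. The sum is $\lle D^{3/2}Z^{1/2}(Dz)^{1/2}=(XDz)^{1/2}$, and $D^3z\ll X$ gives the second.

For $p=5$, let $d_1$ and $d_2$ be the products of the norms of the primes, of residue characteristic greater than $n$, whose inertia in $M/F$ has order $4$ and $2$ respectively. Then
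\[
\Delta_E\asymp D^2d_1,\qquad z\asymp d_1d_2^2,\qquad D^5d_1^3d_2^2f^4\ll X.
\]
The integers $d_1,d_2,f$ determine $S$. With these in dyadic ranges there are $\lle D^{3/2}d_1d_2f$ triples, so the sum in \eqref{two} is $\lle D^{5/2}d_1^2d_2^2f\ll(Xz)^{1/2}$. By \eqref{triple} and $z\ll X$, both bounds follow.

Let $\eta>0$ be small. By \eqref{two}, the range $z\leq X^{0.65}$ contributes $\lle X^{0.825}$. If $X^{0.65}<z\leq X^{1-\eta}$, then $\Delta_E^{1/2}X^{1/100}\ll X^{0.0975}$ by \eqref{size}, while $z^{1/6}>X^{0.108}$. So we may apply Proposition \ref{ev} with $Y$ a small multiple of $z^{1/6}$, and there are no relations. The contribution is $\lle X^{2/3}z^{1/6}\leq X^{5/6-\eta/6}$.

\subsection{The critical range}

Suppose finally that $z>X^{1-\eta}$, so that $\Delta_E,f\ll X^\eta$. We apply Proposition \ref{ev} with $Y=X^{1/6+\eta}$. By \eqref{two}, the term $1/Y$ contributes $\lle X^{5/6-\eta}$. It remains to count relations. Constants in exponents $O(\eta)$ depend only on $n$.

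Put $d=[E:\Q]$. Call an element of $E$ {\it small} if its Weil height is $X^{O(\eta)}$. There are $X^{O(\eta)}$ small elements. Each becomes integral after multiplication by a positive integer $q\leq X^{O(\eta)}$.

To a relation $\alpha$ we attach
\[
u=\alpha+\tau\alpha,\qquad v=\alpha-\tau\alpha,\qquad\nu=\alpha\cdot\tau\alpha,\qquad\text{so that}\qquad u^2=4\nu+v^2.
\]
We have $\nu\cO_E=\mf n^\phi\mf e^2$, where $\mf n=\N_{M/E}\mf y$ has norm $X^{1/3+O(\eta)}$. Also $v^2\cO_E=\mf d_{M/E}\mf v^2$, where $\mf d_{M/E}$ is the relative discriminant and $\mf v\subset\cO_E$. Both $\nu$ and $v^2$ are integers of $E$ with house at most $X^{1/d+O(\eta)}$ and norm $\gg z$. Therefore all of their conjugates have absolute value $X^{1/d+O(\eta)}$, and $\N\mf v\leq X^{O(\eta)}$.

For $p=3$ we use the following form of \cite[Theorem 3.8]{HV}. The canonical height is absolute and normalized to be asymptotic to $\frac12h(x)$.

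\begin{theorem}[Helfgott--Venkatesh]\label{hv}
There is a function $\beta(t)$ on $[0,1]$, with $\beta(t)=o(1-t)$ as $t\to1$, having the following property. Take an integral Weierstrass equation of rank $r$ over a field of degree $d$. Let $s$ be the number of places that are infinite or divide its discriminant. Then for $h_0\geq1$, $t\in[0,1]$ and $\epsilon>0$, the number of integral points of canonical height at most $h_0$ is at most
\[
O_{d,\epsilon}(1)^{s}(1+\log h_0)^2\exp\bigl(tdh_0+(\beta(t)+\epsilon)r\bigr).
\]
\end{theorem}

\begin{lemma}\label{three}
If $p=3$ and $\eta$ is small enough, then $\mathcal R_M(Y)\ll Y$.
\end{lemma}

\begin{proof}
By Minkowski's theorem, there is a nonzero $y\in\mf n$ of house $\ll(\Delta_E^{1/2}\N\mf n)^{1/d}$. All of its conjugates have absolute value $X^{1/(3d)+O(\eta)}$, and $y\mf n^{-1}$ has norm $X^{O(\eta)}$. So $\kappa=\nu/y^3$ is small. Since $M$ is fixed, there are $\lle X^{O(\eta)}$ possibilities for the pair $(\kappa,v^2)$. Fix one, and choose $q$ with $q\kappa$ integral. Then
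\[
(4\kappa q^3u)^2=x^3+k,\qquad\text{where } x=4\kappa q^2y\text{ and } k=16\kappa^2q^6v^2\neq0.
\]
This is an integral point on a fixed curve, and it determines $\alpha$ up to conjugation.

Both $x$ and $k^{1/3}$ are algebraic integers of house at most $X^{1/(3d)+O(\eta)}$. Over $\overline\Q$, the curve is isomorphic to the one with $k=1$. So the point has canonical height
\[
\tfrac12h(x/k^{1/3})+O(1)\leq\Bigl(\frac1{6d}+O(\eta)\Bigr)\log X.
\]
We have $s=o(\log X)$. By $2$-descent, $r$ is at most $O(s)$ plus the $2$-rank of the class group of the algebra $E[T]/(T^3+k)$. This algebra has discriminant $X^{O(1)}$, so $r\leq c\log X$ for some $c=c(n)$. Choose $t<1$ so close to $1$ that $\delta_2=(1-t)/6-c\beta(t)$ is positive. Theorem \ref{hv} gives $\mathcal R_M(Y)\lle X^{1/6-\delta_2+O(\eta)}$. Since $\delta_2$ does not depend on $\eta$, the lemma follows.
\end{proof}

\begin{lemma}\label{five}
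If $p=5$, then for fixed $E/F$ we have $\sum_M\mathcal R_M(Y)\lle Y^2X^{O(\eta)}$.
\end{lemma}

\begin{proof}
For every $M$, the automorphism $\sigma$ restricts to the nontrivial automorphism of $E/F$. So there are $\lle Y^2X^{O(\eta)}$ possibilities for $\nu$ in total.

Put $\rho=v/\sigma v$. Since $\tau v=-v$, we have $\rho\in E$ and $\rho\cdot\sigma\rho=-1$. The ideal $\mf d_{M/E}$ is $\sigma$-invariant, so $\rho\cO_E=\mf v/\sigma\mf v$. All conjugates of $\rho$ have absolute value $X^{O(\eta)}$. Hence $\rho$ is small.

Fix $\nu$ and $\rho$. The identity $v^2=\rho^2\sigma(v^2)$ becomes
\[
(u-\rho\,\sigma u)(u+\rho\,\sigma u)=4(\nu-\rho^2\sigma\nu).
\]
If the right side vanishes, then $u=\pm\rho\,\sigma u$. Applying $\sigma$ gives $u=\rho\cdot\sigma\rho\cdot u=-u$, so $u=0$. Otherwise choose $q$ with $q\rho$ integral. Then $q(u-\rho\,\sigma u)$ is a divisor, of house $X^{O(1)}$, of a fixed nonzero integer of $E$. It has $\lle1$ possible values, and each determines both factors and hence $u$. Finally, $u$ and $\nu$ determine $M=E(\alpha)$, and determine $\alpha$ up to conjugation.
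\end{proof}

For $p=3$, Lemma \ref{three} shows that the relations also contribute $\lle X^{5/6-\eta}$. For $p=5$ there are $X^{O(\eta)}$ choices of $F$, $E$ and $f$, so by Lemma \ref{five} the relations contribute $\lle X^{1/2+O(\eta)}$. Taking $\eta$ small completes the proof of Theorem \ref{groups}(a) in degree $n$. \hfill$\Box$

\part{The Sieve}

Throughout this part, $\gamma=33/40=0.825$.

\section{Uniformity estimates}

\begin{proposition}\label{unif}
To each admissible field $F$ of degree less than $n$ we can attach a number $B_F\geq\Delta_F$ such that
\[
N_F(Z)\ll\Delta_F^\epsilon(Z+B_FZ^\gamma)
\]
for all $Z>0$, and such that $\sum_FB_F\Delta_F^{-3\gamma+\epsilon}$ converges for small $\epsilon$.
\end{proposition}

\begin{proof}
Write $\Delta=\Delta_F$. The choice $B_F=\Delta^{13/8}$ always gives the required bound: use the first bound of Lemma \ref{cubic} for $Z\leq\Delta^{5/3}$, and the second otherwise.

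Let $D\leq\Delta<2D$, with $D$ a large power of $2$. Call $F$ {\it good} if its Galois group contains a transposition and, with $X=2D$, it is not exceptional over its maximal subfield $F_0$. Note that $\Delta_{F_0}\leq\Delta^{1/2}$. By induction, Lemma \ref{transp} and Proposition \ref{ideals}, all but $O(D^{5/6})$ of our fields are good.

We claim that $B_F=\Delta^{1.45}$ works for good $F$. Lemma \ref{cubic} gives this if $Z\leq\Delta^{1.4}$ or $Z\geq\Delta^{1.9}$. Otherwise set $Y=(\Delta^3/Z)^{1/4}\geq\Delta^{0.275}$, so that $I_F(Y)\gg Y\Delta^{-\epsilon}$. The map $(R,\mf a)\mapsto\cO_F+\mf aR$ multiplies $\Delta(R)$ by $\N\mf a^4$, and its fibers are controlled by the divisor bound. Hence
\[
N_F(Z)\ll\Delta^\epsilon N_F(\Delta^3)/Y\ll\Delta^{9/4+2\epsilon}Z^{1/4}\ll\Delta^{1.45}Z^\gamma.
\]
The series converges because $1+1.45$ and $5/6+13/8$ are both less than $3\gamma=2.475$.
\end{proof}

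\section{Executing the sieve}

\subsection{The expansion for weighted cubic rings}

\begin{proposition}\label{rings}
Let $F$ be as in Proposition \ref{unif}, and put $B=\Delta_F^\epsilon B_F\N\mf m^{3/5}$. The residues $r_c$ of $\xi_F(s,\mf m)$ at $c\in\{1,5/6\}$ are $O(B)$, and for all $Y>0$
\[
\sum_R\frac{\omega_{\mf m}(R)}{|\Aut R|}\psi\Bigl(\frac{\Delta(R)}Y\Bigr)=\sum_{c\in\{1,5/6\}}r_c\widetilde\psi(c)Y^c+O(BY^\gamma).
\]
If $[F:\Q]\leq2$, this also holds when $\psi$ is the indicator function of $[0,1]$.
\end{proposition}

\begin{proof}
By a dyadic partition of unity, we may assume in the smooth case that $\psi$ is supported in $[1/2,2]$. Our estimates will involve only finitely many derivatives of $\psi$. Put $W=\Delta_F^4\N\mf m^{3.1}$, and note that $(\Delta_F\N\mf m)^\epsilon W^{1-\gamma}\leq B$.

Move the contour to $\Re s=-\epsilon$. By Theorem \ref{shintani}(b) and Lemma \ref{cubic}, the error in the expansion is $O(W)$ for $Y\geq1$. This is $O(BY^\gamma)$ when $Y\geq W$.

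Next, $\omega_{\mf m}(R)\ll\N\mf m^\epsilon\N\mf c$, where $\mf c$ is the largest divisor of $\mf m$ such that $R$ has the form $\cO_F+\mf cR'$. So for $Y\leq2W$, Proposition \ref{unif} bounds the left side by
\[
\ll\N\mf m^\epsilon\sum_{\mf c\mid\mf m}\N\mf c\cdot N_F(2Y/\N\mf c^4)\ll BY^\gamma.
\]
Compare these two estimates at $Y=W$ and $Y=2W$, for one fixed nonzero $\psi\geq0$. We obtain $r_cW^c\ll BW^\gamma$ for both $c$. Hence $r_cY^c\ll BY^\gamma$ for all $Y\leq W$. This proves the expansion in that range, and also that $r_c\ll B$.

In the sharp case, it suffices to treat the indicator function of $(1/2,1]$ for $Y\geq W$. Put $T=(Y/W)^{1-\gamma}$. Take a smooth majorant and minorant that differ from it on a set of measure $O(1/T)$ and have Mellin transforms $\ll_A|s|^{-1}(1+|s|/T)^{-A}$. The main terms change by $O(BW^\gamma\cdot Y/(WT))=O(BY^\gamma)$. As $[F:\Q]\leq2$, the integral over $\Re s=-\epsilon$ is $O(WT^{4.1})$. This is also $O(BY^\gamma)$, because $4.1(1-\gamma)<\gamma$.
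\end{proof}

\subsection{From rings to fields}

\begin{proposition}\label{fields}
Let $F$ be as in Proposition \ref{unif}. For all $Y>0$,
\begin{align}
\sum_{[K:F]=2}\psi\Bigl(\frac{\Delta_{K/F}}Y\Bigr)&=a_2(F)\Delta_F^2\widetilde\psi(1)Y+O(\Delta_F^{3/5}Y^\gamma),\label{quad}\\
\sum_{[K:F]=3}\frac{\psi(\Delta_{K/F}/Y)}{|\Aut(K/F)|}&=a_3(F)\Delta_F^3\widetilde\psi(1)Y+b_3(F)\Delta_F^{5/2}\widetilde\psi(5/6)Y^{5/6}+O(\Delta_F^\epsilon B_FY^\gamma).\label{cub}
\end{align}
The indicator function of $[0,1]$ is allowed in \eqref{quad} if $[F:\Q]\leq3$, and in \eqref{cub} if $[F:\Q]\leq2$.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.1]{CDO},
\[
\sum_{[K:F]=2}\Delta_{K/F}^{-s}=-1+\frac1{2^{r_2}\zeta_F(2s)}\sum_{\mf c\mid2}\N(2/\mf c)^{1-2s}\sum_\chi L(s,\chi),
\]
where $\chi$ runs over the ray class characters modulo $\mf c^2$ with $\chi^2=1$. There are $O(\Delta_F^{1/2+\epsilon})$ of these. On $\Re s=\gamma$, each $L$-function is $\ll\Delta_F^{(1-\gamma)/2+\epsilon}|s|^{O(1)}$. This gives \eqref{quad} for smooth $\psi$.

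For the sharp cutoff, it is enough to evaluate each $\sum_{\N\mf a\leq Y}\chi(\mf a)$ with error $O(\Delta_F^{(1-\gamma)/2+\epsilon}Y^\gamma)$. This is trivial for $Y\leq\Delta_F^{1/2}$. For larger $Y$, use Perron's formula with height $T=(Y/\Delta_F^{1/2})^{2/7}$ and move to $\Re s=1/2$. The error is
\[
\ll Y^\epsilon\bigl(Y/T+Y^{1/2}\Delta_F^{1/4}T^{3/4}\bigr)\ll Y^{5/7+\epsilon}\Delta_F^{1/7},
\]
which suffices.

For \eqref{cub}, we use the switching identity of \cite[\S\S3, 9]{BST}, whose proof is local and applies over any discrete valuation ring. A cubic ring $R$ has $\omega_{\mf p}(R)$ subrings of index $\mf p$. The number of its overrings of index $\mf p$ is $0$ if $R$ is maximal at $\mf p$, is $\omega_{\mf p}(R')$ if $R=\cO_F+\mf pR'$, and is $1$ otherwise. So the indicator function of maximality at $\mf p$ is
\[
1-\#\{\text{overrings of index }\mf p\}+(\omega_{\mf p}(R')-1)\cdot1_{R=\cO_F+\mf pR'}.
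\]
Multiplying over $\mf p$ and passing to overrings, we get
\[
\sum_{K}\frac{\Delta_{K/F}^{-s}}{|\Aut(K/F)|}=\sum_{\mf{abc}\text{ squarefree}}\frac{\mu(\mf{ac})}{\N\mf a^{2s}\N(\mf{bc})^{4s}}\,\xi_F(s,\mf{ab}),
\]
where $K$ runs over all \'etale cubic $F$-algebras.

Apply Proposition \ref{rings} to each term. Since $2\gamma-3/5>1$, the residues and the errors are absolutely summable, and the total error is $O(\Delta_F^\epsilon B_FY^\gamma)$. By Theorem \ref{shintani}(a), the sieve multiplies the residue at $5/6$ by the product over $\mf p$ of
\[
1-q^{-5/3}(1+q^{-1/3})+q^{-11/3}=(1-q^{-5/3})(1-q^{-2}),\qquad q=\N\mf p.
\]
The result is $b_3(F)\Delta_F^{5/2}$. Finally, we remove the algebras that are not fields using \eqref{quad}. The remaining coefficient of $\widetilde\psi(1)Y$ is the density of cubic extensions of $F$, which is $a_3(F)\Delta_F^3$ by \cite{DW2}.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{groups}}

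Let $G$ be admissible of degree $n$ and contain a transposition. By Lemma \ref{transp}, $G=S_m\wr H$ with $m\in\{2,3\}$ and $H$ admissible. Counting pairs $F\subset K$ in two ways, with $F$ having Galois group $H$ and $[K:F]=m$, gives
\[
\sum_F\frac1{|\Aut F|}\sum_{[K:F]=m}\frac{\psi(\Delta_K/X)}{|\Aut(K/F)|}=\sum_K\frac{\#\{F\subset K\}}{|\Aut K|}\,\psi\Bigl(\frac{\Delta_K}X\Bigr).
\]
All fields $K$ that occur are admissible. On the right, those without a transposition contribute $O(X^{5/6-\delta})$ by Part III. By Lemma \ref{transp}, the others are exactly the fields with group $G$. Each has weight $1/2$ if $m=2$ and weight $1$ if $m=3$.

On the left, apply Proposition \ref{fields} with $Y=X/\Delta_F^m$. For $m=2$, the errors sum to $O(X^\gamma)$ by induction, since $2\gamma-3/5>1$. For $m=3$, they do so by Proposition \ref{unif}. The main terms converge absolutely, since $a_m(F),b_m(F)\ll\Delta_F^{-2+\epsilon}$. This proves Theorem \ref{groups}(b).

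Taking $\psi$ to majorize the indicator function of $[0,1]$ shows that there are $O(X)$ admissible fields of degree $n$ with $\Delta_K\leq X$. The induction is complete, and Theorem \ref{main} follows by summing over $G$. \hfill$\Box$

\subsection{Proof of Theorem \ref{sextic}}\label{s:sextic}

When $n=6$, the base field $F$ is cubic for $m=2$ and quadratic for $m=3$. So Proposition \ref{fields} allows the sharp cutoff, whose Mellin transform is $1/s$. The argument above then gives the asymptotic formula.

It remains to determine the sign. The constant $C_{5/6}(6)$ is a positive multiple of $\zeta(1/3)\sum_Ft_F$. Here $F$ runs over quadratic fields with characters $\chi_F$, and
\[
t_F=w_F\,\frac{L(1,\chi_F)L(1/3,\chi_F)}{\zeta_F(2)\zeta_F(5/3)\Delta_F^3},\qquad w_F=\Bigl(\frac{3+\sqrt3}{2}\Bigr)^{r_1}\Bigl(\frac{\sqrt3}{2}\Bigr)^{r_2}<5.6.
\]
By Platt's verification of GRH \cite{Pl}, $L(s,\chi_F)$ has no zero in $[2/3,1]$ when $\Delta_F\leq400000$. The functional equation then gives $t_F>0$ for these fields. For $F=\Q(i)$ we have $L(1,\chi_F)=\pi/4$, $L(1/3,\chi_F)\geq1-3^{-1/3}$ and $\zeta_F(2)\zeta_F(5/3)\leq\zeta(2)^2\zeta(5/3)^2<13$. So $t_{\Q(i)}>2\cdot10^{-4}$.

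For the remaining fields, partial summation gives $L(1,\chi_F)\leq2+\log\Delta_F$ and $|L(1/3,\chi_F)|\leq3\Delta_F^{2/3}$. Their total contribution has absolute value at most
\[
33.6\sum_{k>400000}k^{-7/3}(2+\log k)<2\cdot10^{-5}.
\]
Hence $\sum_Ft_F>0$. Since $\zeta(1/3)<0$, we conclude that $C_{5/6}(6)<0$. \hfill$\Box$

\end{document}
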